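\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Zb}{{\mathbb Z}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}

\allowdisplaybreaks

\begin{document}

\title[Nonamenability and the range of sofic entropy]{Nonamenability and the range of sofic entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
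Kerr and Li proved that the sofic entropy of an action of an amenable group equals its classical
entropy, whatever the sofic approximation sequence. We show that every countable nonabelian free group
has a mixing algebraic action whose sofic measure entropy runs through a whole interval as the sequence
varies. This answers a question of Bowen. We also show that amenability is equivalent to the uniqueness
of the nonnegative values of sofic entropy, and to their agreement with Rokhlin entropy, within a class
of groups that contains the cubulated hyperbolic groups and the residually finite amenable groups and is
closed under direct products, free products, and finite extensions. The main step is a counterexample to
L\"uck approximation in positive characteristic for free groups.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Bow10} Lewis Bowen defined an entropy for measure-preserving actions of a countable sofic group $G$
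by counting models for the dynamics along a sofic approximation sequence $\Sigma$. Kerr and Li removed his
generator hypothesis and introduced a topological counterpart \cite{KerLi11}. One thus has invariants
$h_{\Sigma ,\mu} (X,G)$ and $h_\Sigma (X,G)$ with values in $\{ -\infty \} \cup [0,\infty ]$, the value $-\infty$
meaning that there are no models at all. The main result of \cite{KerLi13}, which extends \cite{Bow12}, says that
for amenable $G$ these are the classical entropies. In particular they do not depend on $\Sigma$.

For nonamenable groups it has long been known that an action can have models along one sequence and none along
another \cite[Thm.\ 4.1]{Bow20}. Whether two \emph{nonnegative} values can occur is a harder question.
Airey, Bowen, and Lin found a subshift, over a certain free product of finite cyclic groups, with two different
positive topological entropies \cite{AirBowLin22}, and X.~Li and Z.~Liu recently showed that sofic mean dimension
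can also depend on $\Sigma$ \cite{LiLiu26}. For measure entropy the question has, to our knowledge, remained open
for every group. It is Problem~1 of \cite{Bow20} and is raised again in \cite[Remark~2]{AirBowLin22}. The extra
difficulty is that the models along the two sequences must have the same local statistics. Problem~2 of
\cite{Bow20} asks whether the sofic entropy of a free ergodic action, if it is not $-\infty$, must equal the
Rokhlin entropy. A positive answer would have been the natural extension of \cite{KerLi13} to all sofic groups.

We answer both questions in the negative and obtain a converse to the theorem of Kerr and Li for a large class
of groups. Let $G$ be a countable nonabelian free group or a nonamenable cubulated hyperbolic group, and let $b>0$.
We construct a closed shift-invariant subgroup $X\subseteq W^G$, with $W$ a finite abelian group, whose Haar measure
$\mu$ is mixing and such that for every $t\in [0,b]$ there is a $\Sigma$ with
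\[
h_{\Sigma ,\mu} (X,G) = h_\Sigma (X,G) = t
\]
(Theorem~\ref{T-interval}). Next let $\cC$ be the smallest class of countable groups which contains the residually
finite amenable groups, the free groups, and the cubulated hyperbolic groups, and is closed under direct and free
products of two members and under passage to overgroups of finite index. We prove that an infinite group in $\cC$ is
amenable if and only if none of its free ergodic actions has two different positive sofic entropies. The same holds
for continuous actions, and amenability is also equivalent to a positive answer to Bowen's second problem for the group
(Theorem~\ref{T-converse}). The implications that start from amenability are those of \cite{KerLi13}, and it is their
converses that are new. We do not know whether the converses hold for all sofic groups.

Both theorems come from a statement in linear algebra (Theorem~\ref{T-rank}). For every prime $p$ there is a square matrix
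over the group algebra $\Fb_p H$ of a finitely generated free group $H$ whose normalized nullity tends to zero along one
residual chain and stays bounded away from zero along another. Over the rationals this is ruled out by L\"uck's
approximation theorem \cite{Luc94}, and the example refutes the conjectured analogue of that theorem in positive
characteristic (see \cite{Jai19}).

The matrix encodes a recurrence which expresses each value of a function in terms of values at lower heights.
If a finite quotient remembers the height modulo a large integer, then a solution is determined by a small fraction of
its values. This use of a height is borrowed from the upper bound in OpenAI's construction of a group without fixed price
\cite{OAI26}. The main work is to find quotients that carry many solutions. We obtain these as Taylor coefficients of
functions on a tower of covers of the affine plane defined by Lang's equation \cite{Lan56}. The construction was suggested
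by the configuration of rational curves in the supersingular locus of a Hilbert modular surface \cite{BacGor99}, but the proof
is elementary. It adapts three known ideas: ramification in such towers is bounded independently of the level, as Taguchi
and Gardeyn showed for Drinfeld modules \cite{Tag92,Gar02}; Cartier operators contract degrees, as in the proof of Christol's
theorem \cite{Chr79}; and jets can be recovered from their restrictions to lines, as in the multiplicity codes of
\cite{KopSarYek14}. In the language of coding theory, the solutions form a Tanner code of positive rate in a range where counting
constraints gives nothing. That rate problem is studied for coset complexes in \cite{DinLiuZha23} and in the recent preprint
\cite{Coset26}, neither of which is used here.

Section~\ref{S-subshifts} contains two lemmas on the entropy of linear subshifts. The tower is analyzed in
Section~\ref{S-tower} and converted into a recurrence in Section~\ref{S-recurrence}. In Section~\ref{S-topological} we transfer the
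recurrence to other groups and compute topological entropy, and in Section~\ref{S-measure} we treat measure entropy and prove the two
main theorems. The work of Agol and Wise enters only in Lemma~\ref{L-class}(2), which is not needed for free groups of large rank.

We finish by fixing some terminology. Groups are countable and discrete, and $e$ denotes the identity. A {\it residual chain} is a
decreasing sequence of finite-index normal subgroups with trivial intersection. A hyperbolic group is {\it cubulated} if it acts
properly and cocompactly on a CAT(0) cube complex. Finitely generated virtually free groups and fundamental groups of closed hyperbolic
surfaces are examples. For measure-preserving actions, free means essentially free. The {\it Rokhlin entropy} of an ergodic action is
the infimum of the Shannon entropies of its countable generating partitions. It is an upper bound for every sofic entropy of the action
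\cite[Sect.\ 1.7]{Bow20}. A prime $p$ is fixed throughout, and $\dim$ with no subscript means dimension over $\Fb_p$. The uniform
probability measure on a finite set is denoted by $\zeta$.

\section{Entropy of linear subshifts}\label{S-subshifts}

Let $G$ be an infinite group and $W$ a finite-dimensional $\Fb_p$-vector space. Then $G$ acts on $W^G$ by $(gw)(h) = w(g^{-1} h)$.
A {\it linear subshift} is a closed $G$-invariant subspace $X$ of $W^G$. For a finite $G$-set $V$ we write $\Map (V,X)$ for the vector
space of $G$-equivariant maps $V\to X$. Sending $\varphi$ to the function $v\mapsto \varphi (v)(e)$ identifies $\Map (V,W^G )$ with $W^V$.
For a finite-index subgroup $N$ of $G$, evaluation at the coset $N$ identifies $\Map (G/N,X)$ with the space $\Fix_N (X)$ of
$N$-fixed points of $X$.

All the sofic approximation sequences that we construct are sequences $\Sigma = \{ V_i \}_{i=1}^\infty$ of finite $G$-sets in which the
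proportion of points fixed by any given $g\neq e$ tends to zero. For such a $\Sigma$ and a $G$-invariant Borel probability measure $\mu$
on $X$ one has
\begin{align*}
h_\Sigma (X,G) &= \inf_{U,\delta} \limsup_{i\to\infty} \frac{1}{|V_i |}
\log \big| \{ \varphi\in\Map (V_i ,W^G ) : \varphi_* \zeta (U) \geq 1-\delta \} \big| , \\
h_{\Sigma ,\mu} (X,G) &= \inf_{\cO} \limsup_{i\to\infty} \frac{1}{|V_i |}
\log \big| \{ \varphi\in\Map (V_i ,W^G ) : \varphi_* \zeta \in\cO \} \big| .
\end{align*}
Here $U$ ranges over the open neighbourhoods of $X$ in $W^G$, $\delta$ over the positive numbers, and $\cO$ over the weak$^*$ neighbourhoods
of $\mu$ among the probability measures on $W^G$. For the agreement of these formulas with the definitions in \cite{KerLi11,KerLi13} see the
appendix of \cite{AirBowLin22} and \cite[Sect.\ 3]{Aus16}. It is clear from them that $h_{\Sigma ,\mu} (X,G) \leq h_\Sigma (X,G)$ and that
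$h_\Sigma (X,G)$ is monotone in $X$. If $\beta$ denotes the uniform product measure on $\{ 0,1 \}^G$, then by \cite[Sect.\ 8]{Bow10}
\begin{equation}\label{E-Bernoulli}
h_{\Sigma ,\mu\times\beta} (X\times \{ 0,1 \}^G ,G) = h_{\Sigma ,\mu} (X,G) + \log 2 .
\end{equation}

The next two lemmas are of a standard type (compare \cite{GabSew19,Hay19}).

\begin{lemma}\label{L-finite type}
Let $\theta : W^G \to W$ be a continuous linear map and let $Z$ be the set of all $w\in W^G$ such that $\theta (gw) = 0$ for every $g\in G$. Then
\[
h_\Sigma (Z,G) = (\log p) \limsup_{i\to\infty} \frac{\dim \Map (V_i ,Z)}{|V_i |} .
\]
\end{lemma}

\begin{proof}
Every element of $\Map (V_i ,Z)$ is counted in the formula for $h_\Sigma (Z,G)$, which gives one inequality. For the other, take $U = \ker\theta$,
which is open. The linear map $\varphi\mapsto\theta\circ\varphi$ from $\Map (V_i ,W^G )$ to $W^{V_i}$ has kernel $\Map (V_i ,Z)$, and if
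$\varphi_* \zeta (U) \geq 1-\delta$ then $\theta\circ\varphi$ has at most $\delta |V_i |$ nonzero coordinates. The number of such vectors is at most
$\exp (c_\delta |V_i |)$, where $c_\delta \to 0$ as $\delta\to 0$.
\end{proof}

Write $\cL$ for the countable vector space of continuous linear functionals $W^G \to\Fb_p$. The characters of $W^G$ are the functions
$\widehat{\ell} = \exp (2\pi \sqrt{-1}\, \ell /p)$ for $\ell\in\cL$.

\begin{lemma}\label{L-Haar}
Let $X\subseteq W^G$ be a linear subshift with Haar measure $\mu$, and for each $i$ let $C_i$ be a subspace of $\Map (V_i ,W^G )$. Suppose that the
following hold for every $\ell\in\cL$.
\begin{enumerate}
\item If $\ell$ vanishes on $X$, then for all large $i$ we have $\ell\circ\varphi = 0$ for every $\varphi\in C_i$.

\item If $\ell$ does not vanish on $X$, then the proportion of pairs $(v,v' ) \in V_i^2$ such that $\ell (\varphi (v)) = \ell (\varphi (v' ))$ for every
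$\varphi\in C_i$ tends to zero.
\end{enumerate}
Then for every neighbourhood $\cO$ of $\mu$ the proportion of $\varphi\in C_i$ with $\varphi_* \zeta \in\cO$ tends to one. In particular,
$h_{\Sigma ,\mu} (X,G) \geq (\log p) \limsup_i \dim C_i /|V_i |$.
\end{lemma}

\begin{proof}
Choose $\varphi\in C_i$ uniformly at random. Since the characters span a dense subspace of $C(W^G )$, it is enough to show that
$\varphi_* \zeta (\widehat{\ell} ) \to \mu (\widehat{\ell} )$ in probability for each $\ell$. If $\ell$ vanishes on $X$ then both sides equal $1$ for
large $i$. Otherwise $\mu (\widehat{\ell} ) = 0$, and by orthogonality of the characters of $C_i$ the expected value of
$|\varphi_* \zeta (\widehat{\ell} )|^2$ is exactly the proportion in (2).
\end{proof}

\section{A dimension estimate for Artin--Schreier towers over the plane}\label{S-tower}

Fix a power $q$ of $p$ with $q\geq 23p$. In this section $n\geq 2$ is an integer, and the point of each estimate is that it is uniform in $n$.

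For a commutative $\Fb_q$-algebra $S$ put $R_S = M_2 (S[u]/(u^n ))$. An element of $R_S$ has $4n$ {\it coordinates} in $S$, namely the coefficients
of its entries. Raising every coordinate to the $q$th power defines a ring endomorphism $\Phi$ of $R_S$. Let $P$ be the finite group $1+uR_{\Fb_q}$,
and let $m = q^{4(n-1)}$ be its order. Put $A = \Fb_q [x,y]$ and
\[
E(x,y) = \begin{pmatrix} x \\ y \end{pmatrix} \begin{pmatrix} -y & x \end{pmatrix}
= \begin{pmatrix} -xy & x^2 \\ -y^2 & xy \end{pmatrix} , \qquad M = 1+uE(x,y) .
\]
Since $E(x,y)^2 = 0$ we have $M^{-1} = 1-uE(x,y)$. For $\lambda\in\Fb_q$ write $E_\lambda = E(1,\lambda )$.

By a {\it solution} over an $A$-algebra $S$ we mean a $g\in 1+uR_S$ such that
\[
\Phi (g) = gM .
\]
If $g = \sum_{j<n} g_j u^j$ with $g_0 = 1$, this says that $\Phi (g_j ) - g_j = g_{j-1} E(x,y)$ for $1\leq j<n$. Let $B$ be the $A$-algebra presented by
the entries of $g_1 ,\dots ,g_{n-1}$ and these relations, so that solutions over $S$ correspond to $A$-algebra homomorphisms $B\to S$. It is obtained
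from $A$ by successively adjoining roots of $4(n-1)$ polynomials of the form $T^q - T - c$, and so it is a free $A$-module of rank $m$. For $f\in B$ let
$c_f \in A[T]$ be the characteristic polynomial of multiplication by $f$. Then $c_f (f) = 0$.

Suppose that $S$ is a domain and $g$ is a solution over $S$. The solutions $\gamma g$ for $\gamma\in P$ give $m$ distinct homomorphisms
$\psi_\gamma : B\to S$, and these induce an isomorphism $\Frac (S)\otimes_A B \cong \Frac (S)^P$. It follows that there are no other solutions over $S$, and that
\begin{equation}\label{E-charpoly}
c_f (T) = \prod_{\gamma\in P} (T-\psi_\gamma (f)) \quad\text{in } S[T] .
\end{equation}

Give $\Fb_q (x,y)$ the nonarchimedean absolute value with $|a| = 2^{\deg a}$ for nonzero $a\in A$, where $\deg$ is total degree. Let $\Omega$ be a complete
algebraically closed valued extension of this field. There is a solution over $\Omega$. For $d\in\Nb$ set
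\[
B_d = \{ f\in B : |\psi (f)| \leq 2^d \text{ for every $A$-algebra homomorphism } \psi : B\to\Omega \} .
\]
This is an $\Fb_q$-subspace of $B$. By \eqref{E-charpoly},
\begin{equation}\label{E-degree}
\text{for $f\in B_d$, the coefficient of $T^{m-i}$ in $c_f$ has degree at most $id$.}
\end{equation}
We will also use the converse principle: for a multiplicative nonarchimedean norm, if the coefficient of $T^{m-i}$ in a monic polynomial of degree $m$ has
norm at most $2^{id}$ for every $i$, then every root has norm at most $2^d$.

Let $\cT$ be the algebra of power series $\sum a_{kl} \xi^k \eta^l$ over $\Omega$ with $|a_{kl} | 2^{-4(k+l)} \to 0$. It is complete for the Gauss norm
$\max_{k,l} |a_{kl} | 2^{-4(k+l)}$, which is multiplicative and which we also denote by $|\cdot |$. The first lemma says that the cover defined by $B$
splits over a polydisc whose radius does not depend on $n$.

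\begin{lemma}\label{L-polydisc}
Let $\psi : B\to\Omega$ be an $A$-algebra homomorphism. Then there is an $\Fb_q$-algebra homomorphism $\tilde{\psi} : B\to\cT$ such that
$\tilde{\psi} (x) = x+\xi$, $\tilde{\psi} (y) = y+\eta$, and the constant term of $\tilde{\psi} (f)$ is $\psi (f)$ for every $f\in B$. Moreover,
$|\tilde{\psi} (f)| \leq 2^d$ for all $d\in\Nb$ and $f\in B_d$.
\end{lemma}

\begin{proof}
For $z\in R_\cT$ let $|z|$ be the largest norm of a coordinate of $z$. By the ultrametric inequality $|zz' | \leq |z||z' |$, and clearly
$|\Phi (z)| = |z|^q$. Let $g$ be the solution corresponding to $\psi$. We have $\Phi (g) = gM$ and $\Phi (g^{-1} ) = M^{-1} g^{-1}$, while
$|M|, |M^{-1} | \leq 4$. Therefore
\[
|g| \leq 2^{2/(q-1)} \qquad\text{and}\qquad |g^{-1} | \leq 2^{2/(q-1)} .
\]
Put $M' = 1+uE(x+\xi ,y+\eta )$. Since $|x| = |y| = 2$ and $|\xi | = |\eta | = 2^{-4}$, we have $|M' - M| \leq 2^{-3}$. The element
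\[
z = gM' \Phi (g)^{-1} = 1 + g(M' - M)\Phi (g^{-1} )
\]
lies in $1+uR_\cT$, and as $q>5$ it satisfies
\[
|z-1| \leq 2^{2/(q-1)} \cdot 2^{-3} \cdot 2^{2q/(q-1)} = 2^{4/(q-1) - 1} < 1 .
\]
Consequently $|\Phi^k (z^{-1} ) - 1| \leq |z-1|^{q^k} \to 0$, and so the limit
\[
h = \lim_{k\to\infty} \Phi^k (z^{-1} ) \cdots \Phi (z^{-1} ) z^{-1}
\]
exists in $1+uR_\cT$. It satisfies $\Phi (h) = hz$, whence $\Phi (hg) = hz\Phi (g) = hgM'$. Thus $hg$ is a solution over $\cT$, where $\cT$ is made into an
$A$-algebra by $x\mapsto x+\xi$ and $y\mapsto y+\eta$. Let $\tilde{\psi}$ be the corresponding homomorphism. Setting $\xi = \eta = 0$ sends $z$ and $h$ to $1$,
which gives the assertion about constant terms. Finally, $\tilde{\psi} (f)$ is a root of the polynomial obtained from $c_f$ by substituting $x+\xi$ and $y+\eta$
for $x$ and $y$. These two elements have norm $2$, so the last assertion follows from \eqref{E-degree}.
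\end{proof}

\begin{lemma}\label{L-dimension}
We have $\dim_{\Fb_q} B_{11} \geq m/2$.
\end{lemma}

\begin{proof}
We may assume that $B_{11}$ is finite. Let $r\in\Nb$ and $Q = q^r$. The universal solution $g$ over $B$ satisfies
$g = \Phi^r (g) \Phi^{r-1} (M^{-1} ) \cdots \Phi (M^{-1} ) M^{-1}$. Hence the ring $B$ is generated by $A$ and the $Q$th powers, and so every $f\in B$ can be
written as
\begin{equation}\label{E-Cartier}
f = \sum_{0\leq i,j<Q} x^i y^j f_{ij}^Q \qquad\text{with } f_{ij} \in B .
\end{equation}

We claim that if $f\in B_Q$ then every $f_{ij}$ lies in $B_{11}$. Let $\psi : B\to\Omega$ be an $A$-algebra homomorphism and write
$\tilde{\psi} (f) = \sum a_{kl} \xi^k \eta^l$. By Lemma~\ref{L-polydisc} we have $|a_{kl} | \leq 2^{Q+4(k+l)}$. Every monomial occurring in
$\tilde{\psi} (f_{ij} )^Q - \psi (f_{ij} )^Q$ is divisible by $\xi^Q$ or $\eta^Q$. Applying $\tilde{\psi}$ to \eqref{E-Cartier} and discarding all such monomials,
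we get the polynomial identity
\[
\sum_{0\leq i,j<Q} (x+\xi )^i (y+\eta )^j \psi (f_{ij} )^Q = \sum_{0\leq k,l<Q} a_{kl} \xi^k \eta^l .
\]
Now replace $\xi$ by $\xi - x$ and $\eta$ by $\eta - y$, and compare the coefficients of $\xi^i \eta^j$. This yields
\[
|\psi (f_{ij} )|^Q \leq \max_{0\leq k,l<Q} |a_{kl} | 2^{k+l} \leq 2^{11Q} ,
\]
which proves the claim.

By the claim $|B_Q | \leq |B_{11} |^{Q^2}$. On the other hand, take an $A$-basis $f_1 ,\dots ,f_m$ of $B$ and a $d\in\Nb$ such that it is contained in $B_d$.
For $Q\geq d$ the elements $x^i y^j f_k$ with $i+j\leq Q-d$ are linearly independent over $\Fb_q$ and lie in $B_Q$. Therefore
\[
Q^2 \dim_{\Fb_q} B_{11} \geq \dim_{\Fb_q} B_Q \geq m(Q-d)^2 /2 .
\]
Divide by $Q^2$ and let $r\to\infty$.
\end{proof}

Next we restrict to lines through the origin. Over each of them the whole tower is described by a single curve. Put
\[
J = \Fb_q [x,y]/(x,y)^{23} , \qquad J_0 = \Fb_q [s]/(s^{23} ) ,
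\]
and for $\lambda\in\Fb_q$ let $r_\lambda : J\to J_0$ be the substitution $x\mapsto s$, $y\mapsto\lambda s$. A nonzero homogeneous polynomial of degree at most $22$
vanishes at no more than $22$ of the points $(1,\lambda )$. Hence
\begin{equation}\label{E-lines}
\text{an element of $J$ killed by $r_\lambda$ for $23$ values of $\lambda$ is zero.}
\end{equation}

Let $\Lambda = \Fb_q [s,v]/(v^q - v - s^2 )$. This ring is free of rank $q$ over $\Fb_q [s]$, and it is a domain because $v^q - v$ is not a square in $\Fb_q (v)$.
For $a\in\Fb_q$ let $\pi_a : \Lambda\to\Fb_q [[s]]$ be the $\Fb_q [s]$-algebra homomorphism with $\pi_a (v) = a - \sum_{i\geq 0} s^{2q^i}$. Let $\Lambda_{11}$ be the
$\Fb_q$-subspace of all $f\in\Lambda$ such that $|\psi (f)| \leq 2^{11}$ for each of the $q$ homomorphisms of $\Fb_q$-algebras $\psi : \Lambda\to\Omega$ with $\psi (s) = x$.
Define
\[
L = \big\{ (\pi_a (f) \bmod s^{23} )_{a\in\Fb_q} : f\in\Lambda_{11} \big\} \subseteq J_0^{\Fb_q} .
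\]
Note that the subspace $L$ does not depend on $n$.

\begin{lemma}\label{L-local code}
An element of $L$ which vanishes at $q/2$ or more points of $\Fb_q$ is zero.
\end{lemma}

\begin{proof}
Let $f\in\Lambda_{11}$ represent such an element, and let $\Delta\in\Fb_q [s]$ be the determinant of multiplication by $f$. As in \eqref{E-charpoly} we have
$\Delta (x) = \prod_\psi \psi (f)$, so that $\deg\Delta\leq 11q$. We also have $\Delta = \prod_a \pi_a (f)$, so that $\Delta$ vanishes to order at least $23q/2$ at $s=0$.
Thus $\Delta = 0$, and since $\Lambda$ is a domain $f=0$.
\end{proof}

Call a function $w : P\to J$ {\it admissible} if
\begin{equation}\label{E-admissible}
\big( r_\lambda \big( w(\gamma (1+auE_\lambda )) \big) \big)_{a\in\Fb_q} \in L
\end{equation}
for all $\gamma\in P$ and $\lambda\in\Fb_q$.

\begin{lemma}\label{L-admissible}
The space of admissible functions $P\to J$ has dimension at least $|P|/2$ over $\Fb_q$.
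\end{lemma}

\begin{proof}
The products $\Phi^k (M^{-1} ) \cdots \Phi (M^{-1} ) M^{-1}$ converge $(x,y)$-adically to a solution $g$ over $\Fb_q [[x,y]]$ whose value at the origin is $1$.
For $\gamma\in P$ let $\psi_\gamma : B\to\Fb_q [[x,y]]$ correspond to $\gamma g$. For $f\in B_{11}$ define $w_f : P\to J$ by
\[
w_f (\gamma ) = \psi_\gamma (f) \bmod (x,y)^{23} .
\]
By Lemma~\ref{L-dimension} it suffices to show that the linear map $f\mapsto w_f$ is injective and that each $w_f$ is admissible.

Suppose that $w_f = 0$. By \eqref{E-charpoly} the coefficient of $T^{m-i}$ in $c_f$ vanishes to order at least $23i$ at the origin, and by \eqref{E-degree} it has degree at most
$11i$. So $c_f = T^m$, and hence $\psi_\gamma (f) = 0$ for all $\gamma$. Since $B$ is free over $A$ it embeds in $\Frac (\Fb_q [[x,y]]) \otimes_A B$, and we conclude that $f=0$.

Now fix $f\in B_{11}$, $\gamma\in P$, and $\lambda\in\Fb_q$. Make $\Lambda$ and $\Fb_q [[s]]$ into $A$-algebras by $x\mapsto s$ and $y\mapsto\lambda s$, so that $M$ becomes
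$1+s^2 uE_\lambda$. As $E_\lambda^2 = 0$ and $v^q = v+s^2$, the matrix $\gamma (1+vuE_\lambda )$ is a solution over $\Lambda$. Let $\iota : B\to\Lambda$ be the corresponding
homomorphism. Then $\iota (f)$ is a root of the image of $c_f$ in $\Fb_q [s][T]$, and so $\iota (f)\in\Lambda_{11}$ by \eqref{E-degree}.

Let $a\in\Fb_q$ and put $\gamma' = \gamma (1+auE_\lambda )$. Both $\gamma (1+\pi_a (v)uE_\lambda )$ and $\gamma' g(s,\lambda s)$ are solutions over the domain $\Fb_q [[s]]$, so they
differ by left multiplication by an element of $P$. Both have the value $\gamma'$ at $s=0$, so they are equal. Therefore
$r_\lambda (w_f (\gamma' )) = \pi_a (\iota (f)) \bmod s^{23}$, and \eqref{E-admissible} follows.
\end{proof}

\section{Linear recurrences on free groups}\label{S-recurrence}

\begin{definition}
A {\it graded recurrence} on a group $H$ consists of a surjective homomorphism $\chi : H\to\Zb$, a finite set $S\subseteq\chi^{-1} (\{ -1,-2,-3 \} )$, a finite-dimensional
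$\Fb_p$-vector space $W$, and linear maps $T_s : W\to W$ for $s\in S$. For a group $G$ containing $H$ we then define the linear subshift
\[
Z_G = \Big\{ w\in W^G : w(g) = \sum_{s\in S} T_s w(gs) \text{ for all } g\in G \Big\} ,
\]
and for a finite-index normal subgroup $N$ of $G$ we set
\[
\kappa_G (N) = \frac{\dim \Fix_N (Z_G )}{[G:N]} .
\]
\end{definition}

\begin{lemma}\label{L-upper}
Consider a graded recurrence on $H$, a group $G$ containing $H$, and a finite-index normal subgroup $N$ of $G$. Then $\kappa_G (N) = \kappa_H (N\cap H)$. If
$\chi (N\cap H)\subseteq k\Zb$ for some $k\in\Nb$, then $\kappa_G (N) \leq 3(\dim W)/k$.
\end{lemma}

\begin{proof}
The elements of $\Fix_N (Z_G )$ are the solutions of the recurrence on the finite group $G/N$. Each equation involves a single left coset of the image of $H$, and left translation
identifies the equations on any such coset with those on $H/(N\cap H)$. This gives the first assertion.

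For the second we may assume that $k>3$. The homomorphism $\chi$ induces a surjection $H/(N\cap H)\to\Zb /k\Zb$. If a solution vanishes on the fibres over $0$, $1$, and $2$, then the
recurrence shows successively that it vanishes on the fibres over $3,\dots ,k-1$. The first three fibres make up a proportion $3/k$ of the group.
\end{proof}

For $\lambda\in\Fb_q$ let $U_\lambda$ be the subgroup $\{ 1+auE_\lambda : a\in\Fb_q \}$ of $\mathrm{GL}_2 (\Fb_q [u])$, and let $\Gamma$ be the group generated by these $q$ subgroups.
For $\gamma\in\Gamma$ let $\varepsilon (\gamma )$ be the coefficient of $u$ in the upper right entry of $\gamma$. Every element of $\Gamma$ is congruent to $1$ modulo $u$, so
$\varepsilon : \Gamma\to\Fb_q$ is a homomorphism, and $\varepsilon (1+auE_\lambda ) = a$. From now on $H$ denotes the kernel of $\varepsilon$. For $n\geq 2$ let $\Gamma_n$ be the group of
elements of $\Gamma$ congruent to $1$ modulo $u^n$. These subgroups lie in $H$, have $p$-power index, and form a residual chain.

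\begin{lemma}\label{L-free}
The group $\Gamma$ is the free product of the subgroups $U_\lambda$, and $H$ is free of rank $(q-1)^2$.
\end{lemma}

\begin{proof}
Suppose that $a_1 ,\dots ,a_k$ are nonzero and $\lambda_j \neq\lambda_{j+1}$ for all $j<k$. The coefficient of $u^k$ in the product
$(1+a_1 uE_{\lambda_1} ) \cdots (1+a_k uE_{\lambda_k} )$ is
\[
a_1 \cdots a_k \prod_{j=1}^{k-1} (\lambda_{j+1} - \lambda_j ) \cdot \begin{pmatrix} 1 \\ \lambda_1 \end{pmatrix} \begin{pmatrix} -\lambda_k & 1 \end{pmatrix} ,
\]
which is nonzero. This proves the first assertion. The normal subgroup $H$ meets every $U_\lambda$ trivially, so it is free by the Kurosh subgroup theorem. It has index $q$ in a group of
Euler characteristic $2-q$, so its rank is $1-q(2-q)$.
\end{proof}

Call a function $w : \Gamma\to J$ {\it admissible} if \eqref{E-admissible} holds for all $\gamma\in\Gamma$ and $\lambda\in\Fb_q$. These functions form a vector space which is invariant under
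left translation.

\begin{lemma}\label{L-height}
There is a function $\hgt : \Gamma\to\Zb$ with the following properties.
\begin{enumerate}
\item $\hgt (h\gamma ) = \hgt (h) + \hgt (\gamma )$ for all $h\in H$ and $\gamma\in\Gamma$.

\item $\hgt (U_0 ) \subseteq \{ 0,-1 \}$.

\item For every $\gamma\in\Gamma$ there is a nonempty finite set $D(\gamma )\subseteq\Gamma$, on which $\hgt$ equals $\hgt (\gamma ) - 1$, such that every admissible function vanishing on
$D(\gamma )$ vanishes at $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tr : \Fb_q \to\Fb_p$ be the trace, each fibre of which has $q/p$ elements. For $\lambda\in\Fb_q$ let $I_\lambda$ be the indicator function of
$\{ \gamma\in\Gamma : \tr \varepsilon (\gamma ) = \tr\lambda \}$. We define $\hgt$ to be the unique function such that $\hgt (e) = 0$ and, for every $\lambda$, the difference $\hgt - I_\lambda$ is
constant on each coset $\gamma U_\lambda$. It exists by recursion on the length of reduced words in the free product. Indeed each such coset has a unique shortest element, and each $\gamma\neq e$
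fails to be shortest in exactly one of the cosets containing it.

For $h\in H$ we have $I_\lambda (h\gamma ) = I_\lambda (\gamma )$, so the function $\gamma\mapsto\hgt (h\gamma ) - \hgt (h)$ has the defining properties of $\hgt$. This gives (1). On $U_0$ we have
$\hgt = I_0 - 1$, which gives (2).

For (3), let $D(\gamma )$ be the set of elements of $\bigcup_\lambda \gamma U_\lambda$ of height $\hgt (\gamma ) - 1$. There are $q/p\geq 23$ values of $\lambda$ with $I_\lambda (\gamma ) = 1$. For each of
them $I_\lambda$ vanishes at $q - q/p\geq q/2$ points of $\gamma U_\lambda$, and these points belong to $D(\gamma )$. If $w$ is admissible and vanishes on $D(\gamma )$, then Lemma~\ref{L-local code}
shows that $r_\lambda (w(\gamma )) = 0$ for each such $\lambda$. Hence $w(\gamma ) = 0$ by \eqref{E-lines}.
\end{proof}

\begin{theorem}\label{T-rank}
There is a graded recurrence on the free group $H$ such that
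\[
\inf_{n\geq 2} \kappa_H (\Gamma_n ) \geq 1 \qquad\text{and}\qquad \lim_{n\to\infty} \kappa_H \big( \Gamma_n \cap \chi^{-1} (p^n \Zb ) \big) = 0 .
\]
\end{theorem}

\begin{proof}
Put $W = J^{U_0}$. Every element of $\Gamma$ is uniquely of the form $ht$ with $h\in H$ and $t\in U_0$. Thus the formula $\bar{w} (h) = (w(ht))_{t\in U_0}$ defines an $H$-equivariant linear bijection
$w\mapsto\bar{w}$ from $J^\Gamma$ to $W^H$. Set
\[
D = \bigcup_{t\in U_0} \, \bigcup_{\gamma\in D(t)} D(\gamma ) \qquad\text{and}\qquad S = \{ s\in H : sU_0 \cap D\neq\emptyset \} .
\]
These are nonempty finite sets. By Lemma~\ref{L-height} we have $\hgt (D)\subseteq \{ -2,-3 \}$, and hence $\hgt (S)\subseteq \{ -1,-2,-3 \}$. In particular the homomorphism $\hgt |_H$ is nonzero.
Dividing it by the index of its image in $\Zb$ gives a surjective homomorphism $\chi$ with $\chi (S)\subseteq \{ -1,-2,-3 \}$.

If $w$ is admissible and $\bar{w}$ vanishes on $S$, then $w$ vanishes on $D$, and two applications of Lemma~\ref{L-height}(3) give $\bar{w} (e) = 0$. Thus on the space of admissible functions
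$\bar{w} (e)$ is a linear function of $\bar{w} |_S$. Extending this function linearly to $W^S$, we obtain maps $T_s$ such that $\bar{w} (e) = \sum_{s\in S} T_s \bar{w} (s)$ for every admissible $w$.
These define the recurrence. By translation invariance, $\bar{w} \in Z_H$ whenever $w$ is admissible.

Now fix $n\geq 2$ and regard $\Gamma /\Gamma_n$ as a subgroup of the group $P$ of Section~\ref{S-tower}. Each condition \eqref{E-admissible} involves a single left coset of this subgroup. The space of
admissible functions on $P$ is therefore a direct sum of $|P|/[\Gamma :\Gamma_n ]$ copies of the space of $\Gamma_n$-invariant admissible functions on $\Gamma$. By Lemma~\ref{L-admissible} the latter space has
dimension at least $[\Gamma :\Gamma_n ]/2 \geq [H:\Gamma_n ]$, and it embeds in $\Fix_{\Gamma_n} (Z_H )$. This proves the first assertion. The second follows from Lemma~\ref{L-upper}.
\end{proof}

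The number $\kappa_H (N)$ is the normalized nullity of the matrix $1-\sum_{s\in S} T_s \otimes s$ over $\Fb_p H$ in the regular representation of $H/N$. So L\"uck approximation fails over $\Fb_p$, even for a
free group and residual chains of $p$-power index.

\section{Topological entropy in the nonamenable case}\label{S-topological}

For the rest of the paper we fix the recurrence of Theorem~\ref{T-rank}. To use it in a larger group we need finite quotients of that group in which the image of $H$ is prescribed. The following variant
of the congruence extension property provides them.

\begin{definition}\label{D-class}
We write $\cD$ for the class of groups $G$ for which there are an embedding $H\subseteq G$ and a finite-index normal subgroup $H_0$ of $H$ with the following property. For every finite set
$F\subseteq G\setminus \{ e \}$ there is a finite set $F' \subseteq H\setminus \{ e \}$ such that, whenever $K$ is a finite-index normal subgroup of $H$ with $K\subseteq H_0$ and $K\cap F' = \emptyset$, there is a
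finite-index normal subgroup $N$ of $G$ with $N\cap H = K$ and $N\cap F = \emptyset$.
\end{definition}

Obviously $H\in\cD$. To produce $N$ it is enough to find a homomorphism from $G$ to a residually finite group whose kernel misses $F$ and meets $H$ in $K$. For the image of $F\cup H$ is then finite, and so it
injects into some finite quotient. Recall also that a free product of two residually finite groups is residually finite.

\begin{lemma}\label{L-class}
The following hold.
\begin{enumerate}
\item If $G_1 \in\cD$ and $G_2$ is residually finite, then $G_1 \times G_2$ and $G_1 * G_2$ belong to $\cD$.

\item Every nonamenable cubulated hyperbolic group and every nonabelian free group belongs to $\cD$.

\item Every group in $\cC$ is residually finite, and is either amenable or has a finite-index subgroup in $\cD$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We keep the subgroups $H_0 \subseteq H$ of $G_1$. Given $F$, let $F_j \subseteq G_j \setminus \{ e \}$ for $j=1,2$ consist of the nontrivial coordinates of the elements of $F$ in the case of the direct product,
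and of the letters of their reduced forms in the case of the free product. Take the set $F'$ associated to $F_1$. For $K$ as in Definition~\ref{D-class} there are finite-index normal subgroups $N_j$ of $G_j$
missing $F_j$ with $N_1 \cap H = K$. The natural map onto $G_1 /N_1 \times G_2 /N_2$, respectively $G_1 /N_1 * G_2 /N_2$, is then a homomorphism of the required kind.

(2) Let $G$ be a nonamenable cubulated hyperbolic group. By \cite[Thm.\ 6.14]{DahGuiOsi17} it has a hyperbolically embedded subgroup $H^+ = H\times G_{\rm f}$, where $G_{\rm f}$ is the maximal finite normal subgroup
of $G$. Such a subgroup is almost malnormal \cite[Prop.\ 4.33]{DahGuiOsi17} and quasiconvex \cite{Sis16}, and so $G$ is hyperbolic relative to $H^+$ \cite[Thm.\ 7.11]{Bowd12}. For a normal subgroup $K$ of $H^+$
write $G(K)$ for the quotient of $G$ by the normal closure of $K$. We use the following two theorems.
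\begin{itemize}
\item For every finite set $F\subseteq G\setminus \{ e \}$ there is a finite set $F'' \subseteq H^+ \setminus \{ e \}$ such that, if $K\cap F'' = \emptyset$, then the kernel of $G\to G(K)$ misses $F$ and meets
$H^+$ in $K$ \cite[Thm.\ 1.1]{Osi07}.

\item There is a finite-index normal subgroup $H_0^+$ of $H^+$ such that $G(K)$ is virtually special whenever $K$ is contained with finite index in $H_0^+$. This is Wise's malnormal special quotient theorem
\cite{Wis21,AgoGroMan16}, which applies because $G$ is virtually special \cite[Thm.\ 1.1]{Ago13}.
\end{itemize}
Virtually special groups are residually finite \cite{HagWis08}, and normal subgroups of $H$ are normal in $H^+$. We may therefore take $H_0 = H\cap H_0^+$ and $F' = H\cap F''$. This covers the nonabelian free groups of
finite rank, and the free group of countably infinite rank is covered by (1).

(3) The assertion holds for the groups that generate $\cC$, by (2) and \cite{Ago13}. It clearly passes to overgroups of finite index, and it passes to direct products by (1). It remains to consider a free product
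$G_1 * G_2$ of nontrivial residually finite groups. If both have order two then the free product is amenable. Otherwise they have finite quotients of orders $a,b\geq 2$ with $\max (a,b)\geq 3$. Let $G'$ be the kernel of
the map from $G_1 * G_2$ onto the direct product of these quotients. It acts on the Bass--Serre tree with trivial edge stabilizers, and the quotient graph has $ab$ edges and $a+b$ vertices. So $G'$ has a free factor which
is free of rank $(a-1)(b-1)\geq 2$. Retract $G'$ onto this factor and then map it onto $\Zb /k\Zb$. By the Kurosh subgroup theorem the kernel has a free factor which is free of rank at least $k+1$. For large $k$ this kernel
is thus the free product of $H$ with a residually finite group, and it belongs to $\cD$ by (1).
\end{proof}

\begin{lemma}\label{L-chains}
Let $G\in\cD$. Then there are residual chains $\{ N_i \}$ and $\{ N_i' \}$ in $G$ such that $N_i' \subseteq N_i$ and $\chi (N_i' \cap H)\subseteq p^i \Zb$ for all $i$, and $\kappa_G (N_i )$ converges to a number $\alpha > 0$.
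\end{lemma}

\begin{proof}
Take finite sets $F_i$ increasing to $G\setminus \{ e \}$, and let $F_i'$ be as in Definition~\ref{D-class}. Choose $2\leq n_1 < n_2 < \cdots$ with $\Gamma_{n_i} \cap F_i' = \emptyset$, and put
\[
K_i = \Gamma_{n_i} \cap H_0 , \qquad K_i' = K_i \cap \chi^{-1} (p^i \Zb ) .
\]
There are finite-index normal subgroups $\tilde{K}_i$ and $\tilde{K}_i'$ of $G$ which miss $F_i$ and meet $H$ in $K_i$ and $K_i'$, respectively. Set $N_i = \bigcap_{j\leq i} \tilde{K}_j$ and
$N_i' = N_i \cap \bigcap_{j\leq i} \tilde{K}_j'$. These are residual chains with $N_i \cap H = K_i$ and $N_i' \cap H = K_i'$. By Lemma~\ref{L-upper} and Theorem~\ref{T-rank},
\[
\dim W \geq \kappa_G (N_i ) = \kappa_H (K_i ) \geq \frac{\dim\Fix_{\Gamma_{n_i}} (Z_H )}{[H:\Gamma_{n_i} ][H:H_0 ]} \geq \frac{1}{[H:H_0 ]} .
\]
Now pass to a subsequence along which $\kappa_G (N_i )$ converges. The other properties persist.
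\end{proof}

Given such chains and a $\tau\in [0,1]$, choose for each $i$ a finite $G$-set $V_i$ which is a disjoint union of copies of $G/N_i$ and copies of $G/N_i'$, so that the proportion of points lying in copies of the first kind tends to $\tau$.
Then $\Sigma_\tau = \{ V_i \}_{i=1}^\infty$ is a sofic approximation sequence. At the endpoints we take $\Sigma_0 = \{ G/N_i' \}$ and $\Sigma_1 = \{ G/N_i \}$.

\begin{theorem}\label{T-topological}
Let $G\in\cD$. Then $h_{\Sigma_\tau} (Z_G ,G) = \tau\alpha\log p$ for every $\tau\in [0,1]$.
\end{theorem}

\begin{proof}
We have $\kappa_G (N_i )\to\alpha$, and $\kappa_G (N_i' )\to 0$ by Lemma~\ref{L-upper}. Hence $\dim\Map (V_i ,Z_G )/|V_i | \to\tau\alpha$. Apply Lemma~\ref{L-finite type} with
$\theta (w) = w(e) - \sum_{s\in S} T_s w(s)$.
\end{proof}

\section{Measure entropy in the nonamenable case}\label{S-measure}

Because the two chains are nested, a model on $G/N_i$ pulls back to a model on $G/N_i'$ with the same statistics. This is what rules out the value $-\infty$. To obtain a mixing measure we pass to the subshift
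annihilated by all functionals of negligible rank.

\begin{lemma}\label{L-mixing}
Let $G$ be an infinite group, $\{ N_i \}$ a residual chain in $G$, and $Z\subseteq W^G$ a linear subshift. After passing to a subsequence of the chain, there are a linear subshift $X\subseteq Z$ and $G$-invariant subspaces
$C_i \subseteq\Fix_{N_i} (Z)$ of codimension $o([G:N_i ])$ such that
\begin{enumerate}
\item every $\ell\in\cL$ which vanishes on $X$ vanishes on $C_i$ for all large $i$,

\item for every other $\ell\in\cL$, the number $b_i (\ell )$ of distinct functionals $(\ell\circ g)|_{C_i}$ with $g\in G$ tends to infinity,

\item the Haar measure of $X$ is mixing.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d_i = [G:N_i ]$. Since $N_i$ is normal, $G$ acts on $\Fix_{N_i} (Z)$ through $G/N_i$. For $\ell\in\cL$ let $\rk_i (\ell ) \leq d_i$ be the dimension of the span of the restrictions to $\Fix_{N_i} (Z)$ of the functionals
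$\ell\circ g$ for $g\in G$. As $\cL$ is countable, we may pass to a subsequence so that $\rk (\ell ) = \lim_i \rk_i (\ell )/d_i$ exists for every $\ell$. The function $\rk$ is subadditive and $G$-invariant, so
$\cL_0 = \{ \ell\in\cL : \rk (\ell ) = 0 \}$ is a $G$-invariant subspace. It contains every functional vanishing on $Z$. Let $X$ be the annihilator of $\cL_0$ in $W^G$. By Pontryagin duality $X\subseteq Z$, and the functionals
vanishing on $X$ are exactly those in $\cL_0$.

List the elements of $\cL_0$ as $\ell_1 ,\ell_2 ,\dots$, and choose $k_i \to\infty$ so slowly that $\sum_{k\leq k_i} \rk_i (\ell_k ) = o(d_i )$. Define
\[
C_i = \{ w\in\Fix_{N_i} (Z) : \ell_k (gw) = 0 \text{ for all } k\leq k_i \text{ and } g\in G \} .
\]
This is a $G$-invariant subspace of codimension $o(d_i )$, and (1) holds. Restriction to $C_i$ lowers the dimension of a space of functionals by at most this codimension, so that
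\begin{equation}\label{E-orbit}
\liminf_{i\to\infty} b_i (\ell )/d_i \geq \rk (\ell )
\end{equation}
for every $\ell\in\cL$. This gives (2).

For (3), let $\ell\in\cL\setminus\cL_0$ and let $F$ be a nonempty finite subset of the stabilizer of $\ell + \cL_0$ in $G$. For large $i$ the set $F$ injects into $G/N_i$, and by (1) it fixes $\ell |_{C_i}$. Hence
$b_i (\ell )\leq d_i /|F|$, and \eqref{E-orbit} yields $|F|\leq 1/\rk (\ell )$. The stabilizer is therefore finite. It follows that for every $\ell' \in\cL$ there are only finitely many $g\in G$ with $\ell\circ g - \ell' \in\cL_0$.
For all other $g$ the characters $\widehat{\ell} \circ g$ and $\widehat{\ell'}$ are orthogonal in $L^2 (X)$. Since the characters span a dense subspace, the action is mixing.
\end{proof}

\begin{theorem}\label{T-interval}
Let $G$ be a nonabelian free group, a nonamenable cubulated hyperbolic group, or any other group in $\cD$. Let $b>0$. Then there is a linear subshift $X$ over $G$, with mixing Haar measure $\mu$, such that for every $t\in [0,b]$
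there is a sofic approximation sequence $\Sigma$ for $G$ satisfying
\[
h_{\Sigma ,\mu} (X,G) = h_\Sigma (X,G) = t .
\]
Moreover, $G$ has a free mixing action whose sofic measure entropy takes every value in $[\log 2,\, b+\log 2]$.
\end{theorem}

\begin{proof}
By Lemma~\ref{L-class} we have $G\in\cD$ in all cases. Take chains as in Lemma~\ref{L-chains}. Replacing the recurrence by a direct sum of $k$ copies of itself multiplies $\alpha$ by $k$, so we may assume that $\alpha\log p\geq b$.
Apply Lemma~\ref{L-mixing} to $Z_G$ and $\{ N_i \}$, passing to the same subsequence in both chains, to obtain $X$ and the spaces $C_i$.

Let $\tau\in [0,1]$ and write $\Sigma_\tau = \{ V_i \}$. Let $\tilde{C}_i \subseteq\Map (V_i ,W^G )$ consist of the maps whose value at the identity coset of each orbit lies in $C_i$. The elements of $C_i$ are fixed by both $N_i$ and $N_i'$,
so $\tilde{C}_i$ is a direct sum of copies of $C_i$, one for each orbit. We check the hypotheses of Lemma~\ref{L-Haar} for these spaces.

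The first hypothesis follows from Lemma~\ref{L-mixing}(1) and the invariance of $C_i$. For the second, suppose that $\ell$ does not vanish on $X$, and let $i$ be so large that $b_i (\ell )\geq 2$. Then no $\ell\circ g$ vanishes on $C_i$.
If $v$ is the coset of $g$ in one of the orbits, then $\varphi\mapsto\ell (\varphi (v))$ is the functional $\ell\circ g$ applied to the corresponding summand. Points in different orbits therefore give different functionals. Within an orbit
each of the $b_i (\ell )$ possible functionals occurs equally often. The proportion of pairs in Lemma~\ref{L-Haar}(2) is thus at most $1/b_i (\ell )$, which tends to zero.

Since $\dim C_i /[G:N_i ] \to\alpha$, we have $\liminf_i \dim\tilde{C}_i /|V_i | \geq\tau\alpha$. Lemma~\ref{L-Haar} and Theorem~\ref{T-topological} now give
\[
\tau\alpha\log p \leq h_{\Sigma_\tau ,\mu} (X,G) \leq h_{\Sigma_\tau} (X,G) \leq h_{\Sigma_\tau} (Z_G ,G) = \tau\alpha\log p .
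\]
This proves the first assertion. The product of $(X,\mu )$ with the Bernoulli action on $(\{ 0,1 \}^G ,\beta )$ is free and mixing, so the second follows from \eqref{E-Bernoulli}.
\end{proof}

\begin{theorem}\label{T-converse}
Let $G$ be an infinite group in $\cC$. Then the following are equivalent.
\begin{enumerate}
\item $G$ is amenable.

\item No continuous action of $G$ on a compact metrizable space has two different positive sofic topological entropies.

\item No free ergodic action of $G$ on a standard probability space has two different positive sofic measure entropies.

\item For every free ergodic action of $G$ on a standard probability space and every sofic approximation sequence, the sofic measure entropy is either $-\infty$ or equal to the Rokhlin entropy.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $G$ is amenable. By Theorems~5.3 and 6.7 of \cite{KerLi13}, every sofic entropy equals the corresponding classical entropy, which gives (2) and (3). The classical entropy of a free ergodic action equals its Rokhlin entropy
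\cite{SewTuc16}, which gives (4).

Suppose now that $G$ is not amenable. By Lemma~\ref{L-class} it has a subgroup $G_0 \in\cD$ of some finite index $k$. Let $t_1 ,\dots ,t_k$ be representatives for the left cosets of $G_0$. Let $N_i$, $N_i'$, $\alpha$, $X$, $\mu$, and $C_i$
be as in the proof of Theorem~\ref{T-interval} for the group $G_0$, and let $N_i''$ be the intersection of the conjugates of $N_i'$ in $G$. Then $\{ N_i'' \}$ is a residual chain in $G$, so $\Sigma' = \{ G/N_i'' \}$ is a sofic approximation
sequence. So is $\Sigma = \{ G/N_i \}$, because its point stabilizers are the groups $t_j N_i t_j^{-1}$, which for large $i$ all omit any given $g\neq e$. As $\chi (N_i'' \cap H)\subseteq p^i \Zb$, Lemmas~\ref{L-finite type} and \ref{L-upper} give
\begin{equation}\label{E-zero}
h_{\Sigma'} (Z_G ,G) = 0 .
\end{equation}

Let $\iota : W^{G_0} \to W^G$ be extension by zero. This map is continuous, injective, and $G_0$-equivariant. It sends $Z_{G_0}$ into $Z_G$, since each equation of the recurrence involves only one left coset of $G_0$. The measure
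\[
\nu = \frac1k \sum_{j=1}^k (t_j \circ\iota )_* \mu
\]
on $Z_G$ is $G$-invariant. It is ergodic, because a $G$-invariant Borel set has the same measure under each $(t_j \circ\iota )_* \mu$, and this is $0$ or $1$ by the ergodicity of $\mu$.

For $w\in C_i$ let $\mu_w$ be the uniform measure on the finite orbit $G_0 w$. The proof of Theorem~\ref{T-interval} with $\tau = 1$ shows, by way of Lemma~\ref{L-Haar}, that $\mu_w$ lies in any given neighbourhood of $\mu$ for a proportion of
$w\in C_i$ tending to one. The formula $g\mapsto g\iota (w)$ defines equivariant maps on both $G/N_i$ and $G/N_i''$, and each of them pushes $\zeta$ forward to $k^{-1} \sum_j (t_j \circ\iota )_* \mu_w$. Different $w$ give different maps. Therefore
\[
h_{\Sigma ,\nu} (Z_G ,G) \geq \frac{\alpha\log p}{k} > 0 \qquad\text{and}\qquad h_{\Sigma' ,\nu} (Z_G ,G) \geq 0 ,
\]
and the second quantity is zero by \eqref{E-zero}.

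The product of $(Z_G ,\nu )$ with $(\{ 0,1 \}^G ,\beta )$ is free and ergodic. By \eqref{E-Bernoulli} its entropy is $\log 2$ with respect to $\Sigma'$, and is finite and strictly larger with respect to $\Sigma$. So (3) fails. The Rokhlin entropy is
at least the larger value, so (4) fails as well. Finally, $h_\Sigma (Z_G ,G) \geq h_{\Sigma ,\nu} (Z_G ,G) > 0$. Lemma~\ref{L-finite type} and \eqref{E-zero} then show that the linear subshift $Z_G \times\Fb_p^G$ has topological entropy $\log p$ with
respect to $\Sigma'$ and strictly larger entropy with respect to $\Sigma$. So (2) fails.
\end{proof}

We remark that nonamenability was used only to find a finite-index subgroup in $\cD$. By the proof of Lemma~\ref{L-class}, conditions (2), (3), and (4) therefore also fail for every nonamenable free product of two nontrivial residually finite groups,
and for the direct product of a nonabelian free group with any residually finite group. The method needs a rich supply of finite quotients, and it does not decide the question for groups such as $\mathrm{SL}_3 (\Zb )$.

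\end{document}
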